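\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{subclaim}[theorem]{Subclaim}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Separating strongly multiplicative from linear secret sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear secret sharing scheme is strongly multiplicative if, after any unqualified set of players is removed, the product of two shared secrets is a linear combination of products that the remaining players compute locally. Such a scheme exists exactly when no three unqualified sets cover all the players (the $Q_3$ condition). Cramer, Damg{\aa}rd and Maurer (Eurocrypt, 2000) left open whether every linear scheme with this covering property can be replaced by a strongly multiplicative one of polynomially larger size.

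We show that it cannot. We give an explicit $Q_3$ structure on $N$ players that has a linear scheme of size $O(N)$ over every field, while every strongly multiplicative linear scheme for it, over every field, has size $2^{\Omega(N)}$. The bound is unconditional, and it is optimal up to the constant in the exponent. It also holds for the amortized size of schemes with long secrets, and for $d$-multiplicative linear schemes for every $d\ge3$.

Strong multiplicativity resembles the conditions of the reduction from errors to erasures that Saptharishi, Shpilka and Volk used to decode Reed-Muller codes. A strongly multiplicative scheme supplies an error locator for every unqualified set. We show that in a small scheme these locators can be made low-degree polynomials in the error pattern. Erasure correction in the product code then yields a low-degree Nullstellensatz refutation of a system that has none.
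\end{abstract}

\section{Introduction}

We begin with a puzzle.
\begin{quote}
A dealer has shared two secrets among $N$ players, using a linear scheme that hides them from every coalition in some family $\cA$. One of these coalitions now walks out. Each remaining player may apply a bilinear form to his shares of the two secrets. How large must the shares be, if the results are to add up to the product of the secrets?
\end{quote}

If three coalitions in $\cA$ cover all the players, no share size is enough. Otherwise the task is always possible, by a scheme that uses a separate random field element for every maximal coalition. That scheme may be exponentially large even when $\cA$ has a very small ordinary linear scheme, so one would like to do better.

There is a good reason for hope. If nobody walks out, then any linear scheme for such a family can be made to support multiplication by at most doubling its size \cite{CDM00}. In this paper we prove that the departure of one coalition changes the picture completely: the factor of $2$ becomes $2^{\Omega(N)}$.

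In the usual terminology, the puzzle asks for the size of \emph{strongly multiplicative linear secret sharing schemes}. We first describe where these schemes come from.

\subsection{Multiplicative Secret Sharing}

A linear secret sharing scheme is a linear code with one distinguished coordinate, the secret. The other coordinates are divided among the players, and their number is the \emph{size} of the scheme. The sets of players that learn nothing about the secret form its \emph{adversary structure}. A structure is $Q_d$ if no $d$ of its sets cover all the players. Linear schemes are equivalent to monotone span programs \cite{KW93}, and a monotone formula with $s$ leaves gives a scheme of size $s$ over every field \cite{BL88}.

\subsubsection*{Background}

The classical protocols for secure multiparty computation \cite{BGW88,CCD88} use Shamir's scheme \cite{Sha79}, and rely on the fact that a product of two low-degree polynomials has fairly low degree. Hirt and Maurer \cite{HM00} extended their feasibility results to general adversary structures. Cramer, Damg{\aa}rd and Maurer \cite{CDM00} then isolated the algebraic property that the protocols need, in two settings.

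\medskip
{\bf Passive adversaries:} Here the structure must be $Q_2$, and it suffices to have a \emph{multiplicative} scheme, in which the product of two secrets is a linear combination of local products of shares. It is shown in \cite{CDM00} that a $Q_2$ structure with a linear scheme of size $s$ has a multiplicative one of size at most $2s$.

\medskip
{\bf Active adversaries:} For perfect security the structure must be $Q_3$. The protocol of \cite{CDM00} uses a \emph{strongly multiplicative} scheme, one that stays multiplicative after the shares of any unqualified set are discarded. Every $Q_3$ structure has such a scheme of size at most $N2^N$, namely replicated sharing \cite{ISN87,Mau06}. The analogue of the doubling theorem was left open.

\begin{question}[\cite{CDM00}; see also \cite{CDG08,ZLC08}]\label{q:main}
Does every $Q_3$ structure with a linear scheme of size $s$ have a strongly multiplicative linear scheme of size $\mathrm{poly}(s)$?
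\end{question}

\subsubsection*{Erasures, errors and products}

Saptharishi, Shpilka and Volk \cite[Section 3]{SSV17} decode a code $C$ with the help of a second code $E$ and the coordinatewise product $E*C$. Their method refines the error-locating pairs of Pellikaan \cite{Pel92} and of Duursma and K\"otter \cite{DK94}. In place of minimum distances, it uses two properties of the individual error pattern $A$. The code $E$ must contain \emph{locators}, words that vanish on $A$ but not at a prescribed other coordinate. And $A$ must be correctable from \emph{erasures} in a code containing $E*C$.

When the prescribed coordinate is the secret and $E=C$, these are the two requirements of strong multiplicativity. A locator for $A$ exists exactly when $A$ is unqualified, and multiplication without $A$ is possible exactly when the secret coordinate of $C*C$ survives the erasure of $A$. Indeed, Cramer et al.\ \cite{CDG08} had already shown that strongly multiplicative schemes have a decoder of Berlekamp-Welch type, and suggested that this might help with Question~\ref{q:main}.

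We use these two requirements to prove a lower bound. We regard the locator as a \emph{function of the pattern}, and ask how simple this function has to be when the code is short.

\subsection{Our contributions}

Our main result answers Question~\ref{q:main} in the negative.

\begin{theorem}[Main result]\label{thm:main}
For infinitely many $N$ there is an explicit $Q_3$ structure $\cA$ on $N$ players with the following properties.
\begin{enumerate}
\item The sets outside $\cA$ are recognized by a monotone formula of size $O(N)$. Hence $\cA$ has a linear scheme of size $O(N)$ over every field.
\item Over every field, every strongly multiplicative linear scheme for $\cA$ has size $2^{\Omega(N)}$.
\end{enumerate}
\end{theorem}

The implied constants do not depend on the field. In view of replicated sharing, the gap is as large as possible up to these constants, which we make no attempt to optimize.

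Two natural relaxations do not help. One may share a long secret and count the size per field element of the secret. One may also take the two factors from different codes, as the decoder of \cite{SSV17} does.

\begin{theorem}[Error-locating pairs, informal]\label{thm:pairs-informal}
For the same structure $\cA$, every error-locating pair of linear schemes with secrets in $\F^\ell$ has total size $\ell\cdot2^{\Omega(N)}$.
\end{theorem}

Finally, a linear scheme is \emph{$d$-multiplicative} if the product of $d$ secrets is a linear combination of local $d$-fold products of shares. The doubling theorem covers $d=2$. We show that this is the only case with a polynomial bound.

\begin{theorem}[Many factors, informal]\label{thm:d-informal}
For every fixed $d\ge3$ there are explicit $Q_d$ structures on $N$ players that have linear schemes of size $O(N)$, and whose $d$-multiplicative linear schemes all have size $2^{\Omega(N)}$.
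\end{theorem}

These results concern linear schemes. They show that the perfectly secure protocol of \cite{CDM00} cannot in general be made polynomial in the span program size by a better choice of scheme. They do not rule out other protocols, or nonlinear schemes.

\subsection{Related literature}

Small strongly multiplicative schemes are known for special structures. Examples include threshold structures, structures built by composing suitable thresholds \cite{CDM00}, and the near-threshold structures that come from algebraic-geometry codes \cite{CC06}. Zhang, Liu, Chee, Ling and Wang \cite{ZLC08} proved that $3$-multiplicative linear schemes are strongly multiplicative, and gave an efficient conversion in the other direction. Barkol, Ishai and Weinreb \cite{BIW10} showed that the $Q_d$ condition is necessary for $d$-multiplicative sharing even for nonlinear schemes. To our knowledge, no superpolynomial gap between linear and strongly multiplicative schemes was known, even under a computational assumption.

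Strong lower bounds are known for linear schemes themselves. Razborov's rank method \cite{Raz90,Gal01} was used by Robere, Pitassi, Rossman and Cook \cite{RPRC16}, and by Pitassi and Robere \cite{PR17,PR18}, to prove exponential bounds for monotone span programs. The last of these works lifts Nullstellensatz degree to span program size over every field. It is the closest to ours in technique. We take from this line of work the use of Nullstellensatz degree, and the count of monomials behind pattern matrices \cite{She11}. Hiding variables behind pointers goes back to Raz and McKenzie \cite{RM99}.

Those theorems concern two parties, and they do not apply directly here. Our problem involves three unqualified sets, and every way of splitting them into two groups is easy: the small span program for $\cA$ already separates an unqualified set from the complement of a union of two others. Draisma, Kushilevitz and Weinreb \cite{DKW11} studied a similar failure of two-party arguments in deterministic communication complexity. The new ingredients of this paper are a form of lifting that treats each of the two factors separately (Lemma~\ref{lem:main}), and a structure that has a small formula but hides the pointer from both factors.

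The method of \cite{SSV17} has recently been used outside decoding, to construct easy instances of noisy $k$-XOR on expanders \cite{BLRS26,HS26}.

\subsection{Notation and terminology}

Throughout, $\F$ is an arbitrary field and $[n]=\{1,\dots,n\}$.

\begin{itemize}
\item An \emph{adversary structure} on a set $\cP$ of players is a family $\cA$ of subsets of $\cP$ that is closed under taking subsets.

\item A \emph{scheme} is a linear subspace $C\subseteq\F\times\prod_{p\in\cP}\F^{s_p}$. For $c\in C$ we call $c_0\in\F$ the secret and $c_p\in\F^{s_p}$ the share of $p$. We put $\size(C)=\sum_p s_p$.

\item A \emph{locator} of $A\subseteq\cP$ is a word $c\in C$ with $c_0=1$ and $c_p=0$ for all $p\in A$. A set without a locator can reconstruct the secret, and a set with a locator learns nothing about it. The scheme \emph{realizes} $\cA$ if the sets that have locators are exactly the members of $\cA$.

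\item The \emph{degree} of a function $h:\{0,1\}^n\to\F$ is the degree of its unique multilinear representation. For $z\in\{0,1\}^n$ we write $|z|$ for the Hamming weight, and $z_S=\prod_{i\in S}z_i$ for $S\subseteq[n]$.

\item A \emph{system of width $k$} is a list $\Phi=(\varphi_1,\dots,\varphi_m)$ of constraints on $z\in\{0,1\}^n$, where $\varphi_j$ depends only on the variables in a set $I_j\subseteq[n]$ with $|I_j|\le k$.

\item A \emph{certificate of degree $d$} for $\Phi$ over $\F$ is a list of functions $h_1,\dots,h_m:\{0,1\}^n\to\F$ of degree at most $d$, such that $\sum_jh_j=1$, and $h_j(z)=0$ whenever $z$ satisfies $\varphi_j$. This is a convenient form of a Nullstellensatz refutation \cite{BIKPP96}.
\end{itemize}

\begin{definition}[Strong multiplicativity]\label{def:sm}
A scheme $C$ is \emph{strongly multiplicative for $\cA$} if every $A\in\cA$ has a locator in $C$, and for every $A\in\cA$ there are bilinear forms $B_p$ on $\F^{s_p}$, for $p\notin A$, such that
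\begin{equation}\label{eq:mult}
c_0\,c'_0=\sum_{p\notin A}B_p(c_p,c'_p)\qquad\text{for all }c,c'\in C.
\end{equation}
\end{definition}

If $C$ realizes $\cA$, this is the definition of \cite{CDM00}. We do not require that it does, so our lower bound also covers schemes that protect against more sets than those in $\cA$.

\subsection{Proof techniques}

Take three sets $A_1,A_2,A_3\in\cA$, and substitute locators of $A_2$ and $A_3$ into the identity \eqref{eq:mult} for $A_1$. The left side is $1$, and on the right only the players outside $A_1\cup A_2\cup A_3$ contribute. This is why the $Q_3$ condition is necessary. It also shows that the scheme contains an algebraic \emph{proof} of that condition.

We arrange for this to be a proof that a system $\Phi$ is unsatisfiable. The sets $A_2$ and $A_3$ encode an assignment $z$, and the uncovered players correspond to the constraints that $z$ violates. If the two locators were polynomials of degree $D$ in $z$, then \eqref{eq:mult} would be a certificate of degree $2D$. We choose $\Phi$ so that no such certificate exists.

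Of course, locators can depend on $z$ in an arbitrary way. We therefore hide $z$ in a table $y$ with $n$ rows, and let $A_1$ encode a pointer $x$ that selects one entry in each row. A locator is now a function of $y$, with only $\size(C)$ coordinates. Our main lemma says that for most pointers $x$, suitable linear combinations of these locators are low-degree polynomials in the selected entries. The proof is a dimension count followed by the duality of Reed-Muller codes.

The remaining difficulty is that $\cA$ must have a small formula. Such a formula cannot simply check that a set is consistent with \emph{some} pointer or \emph{some} table. It can only check local conditions against values that the set itself displays. So the covering requirement has to force each set to display its values, which means that the other two sets must contain matching information.

For the table, we give $A_2$ and $A_3$ one table each, and let $A_1$ force them to agree on the selected entries \emph{only}. This leaves us free to apply the main lemma to the two tables independently. For the pointer, we write $x=u+v$, and give $u$ to $A_2$ and $v$ to $A_3$. Together the two sets determine $x$, which is what the formula needs. Each of them alone is independent of $x$, which is what the main lemma needs. With only two sets these demands would conflict, in agreement with the doubling theorem.

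\section{Lower Bound For Strongly Multiplicative Schemes}\label{sec:main}

We first record the duality of Reed-Muller codes, with signs that make it valid over every field.

\begin{observation}\label{obs:dual}
For $h:\{0,1\}^n\to\F$ and $S\subseteq[n]$, let
\[
\mu_S(h)=\sum_{z\in\{0,1\}^n}(-1)^{n-|z|}\,z_S\,h(z).
\]
If $\mu_S(h)=0$ for all $S$ with $|S|<n-D$, then $\deg h\le D$. If $h$ is constant, then its value is $\mu_{[n]}(h)$.
\end{observation}
\begin{proof}
For a monomial $z_T$, the sum $\mu_S(z_T)$ is $1$ if $S\cup T=[n]$ and $0$ otherwise. This gives the second statement. For the first, suppose that $\deg h>D$, and let $z_T$ be a monomial of maximal degree in $h$. Put $S=[n]\setminus T$. Then $|S|<n-D$, and $\mu_S(h)$ is the coefficient of $z_T$ in $h$, which is nonzero.
\end{proof}

Fix an integer $\lambda\ge2$. Let $\Sigma=\Z_\lambda$, and let $Y=\{0,1\}^{[n]\times\Sigma}$ be the set of \emph{tables}. For a table $y$ and a \emph{pointer} $x\in\Sigma^n$, the selected assignment is
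\[
y[x]=(y_{1,x_1},\dots,y_{n,x_n})\in\{0,1\}^n .
\]
The next lemma takes an arbitrary choice of one codeword for each table, and turns it into a low-degree choice of one codeword for each assignment.

\begin{lemma}[Main Lemma]\label{lem:main}
Let $0\le D<n$ and $\lambda\ge6n/(D+1)$. Let $C$ be a scheme of size $s$, and let $c:Y\to C$ be any map with $c(y)_0=1$ for all $y$. Then for all but at most an $s\,2^{-D}$ fraction of the pointers $x\in\Sigma^n$, there is a map $\bar c:\{0,1\}^n\to C$ such that:
\begin{enumerate}
\item\label{it:span} $\bar c(z)\in\Span\{c(y): y[x]=z\}$ for every $z$;
\item\label{it:secret} $\bar c(z)_0=1$ for every $z$;
\item\label{it:degree} every coordinate of $\bar c(z)$ has degree at most $D$ in $z$.
\end{enumerate}
\end{lemma}

By item~\ref{it:span}, $\bar c(z)$ vanishes at every player at which all the words $c(y)$ with $y[x]=z$ vanish. So if the words $c(y)$ are locators, then $\bar c(z)$ is a locator of the common part of their patterns.

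\begin{proof}
We work in the space of functions from $Y$ to $\F$. For $x\in\Sigma^n$ and $S\subseteq[n]$, consider the monomial
\[
M_{x,S}(y)=\prod_{i\in S}y_{i,x_i}=y[x]_S .
\]
Let $V_t$ be the span of all the $M_{x,S}$ with $|S|\le t$. Since $\binom nr\le(en/r)^r$, and $en/(r\lambda)\le e/6<1/2$ for $r\ge D+1$, we have
\begin{equation}\label{eq:dim}
\dim V_{n-D-1}\le\sum_{r=D+1}^{n}\binom nr\lambda^{n-r}\le\lambda^n\sum_{r\ge D+1}2^{-r}=\lambda^n2^{-D}.
\end{equation}
Let $U$ be the span of the $s$ share coordinates of $c$, viewed as functions of $y$. Let $V_{n-D-1}\cdot U$ be the span of all products of a function in $V_{n-D-1}$ and a function in $U$, and put
\[
W=V_{n-1}+V_{n-D-1}\cdot U .
\]
Note that $W$ does not depend on a pointer. Call $x$ \emph{good} if $M_{x,[n]}\notin W$.

\begin{subclaim}
At most $s\,\lambda^n2^{-D}$ pointers are not good.
\end{subclaim}
\begin{proof}
Distinct multilinear monomials are linearly independent functions on $Y$. Hence the $\lambda^n$ monomials $M_{x,[n]}$ are linearly independent modulo $V_{n-1}$. The number of them that lie in $W$ is therefore at most $\dim(W/V_{n-1})\le s\cdot\dim V_{n-D-1}$. Now apply \eqref{eq:dim}.
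\end{proof}

Fix a good $x$. Some linear functional vanishes on $W$ and takes the value $1$ on $M_{x,[n]}$. That is, there is $\beta:Y\to\F$ with
\[
\sum_y\beta(y)f(y)=0\quad\text{for all }f\in W,\qquad\sum_y\beta(y)M_{x,[n]}(y)=1 .
\]
Define
\[
\bar c(z)=(-1)^{n-|z|}\sum_{y:\,y[x]=z}\beta(y)\,c(y).
\]
Item~\ref{it:span} holds by construction.

\begin{subclaim}
The map $\bar c$ satisfies items~\ref{it:secret} and~\ref{it:degree}.
\end{subclaim}
\begin{proof}
Let $f(y)$ be any coordinate of $c(y)$, and let $\bar f(z)$ be the same coordinate of $\bar c(z)$. The two signs cancel, so for every $S\subseteq[n]$,
\begin{equation}\label{eq:moments}
\mu_S(\bar f)=\sum_y\beta(y)\,M_{x,S}(y)\,f(y).
\end{equation}
If $f$ is a share coordinate and $|S|<n-D$, then $M_{x,S}f\in W$ and \eqref{eq:moments} is zero. So $\deg\bar f\le D$ by Observation~\ref{obs:dual}. If $f$ is the secret coordinate, then $f=1$, and \eqref{eq:moments} is $0$ for $|S|<n$ and $1$ for $S=[n]$. By the same observation, $\bar f$ is the constant $1$.
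\end{proof}

The two subclaims prove the lemma.
\end{proof}

We now build the adversary structure. Let $\Phi=(\varphi_1,\dots,\varphi_m)$ be an unsatisfiable system of width $k$ on $n$ variables. There are five kinds of players:
\begin{itemize}
\item three \emph{guards} $G_1,G_2,G_3$;
\item $L_{i,a}$ for $i\in[n]$ and $a\in\Sigma$, which encode the first summand of the pointer;
\item $R_{i,a}$ for $i\in[n]$ and $a\in\Sigma$, which encode the second summand;
\item $T_{i,a,b}$ for $i\in[n]$, $a\in\Sigma$ and $b\in\{0,1\}$, which encode the tables;
\item $K_{j,\xi}$ for $j\in[m]$ and $\xi\in\Sigma^{I_j}$, one for each constraint and each way of pointing at its variables.
\end{itemize}

\begin{definition}[The structure]\label{def:structure}
Let $\cA(\Phi,\lambda)=\cA_1\cup\cA_2\cup\cA_3$, where the three families are as follows.

A set $A$ is in $\cA_1$ if:
\begin{itemize}
\item[(1a)] it contains neither $G_2$ nor $G_3$;
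\item[(1b)] for every $i\in[n]$ there are $a,a'\in\Sigma$ such that $A$ contains none of $L_{i,a}$, $R_{i,a'}$, $T_{i,a+a',0}$, $T_{i,a+a',1}$;
\item[(1c)] for every $j\in[m]$ there are $\xi,\xi'\in\Sigma^{I_j}$ such that $A$ contains neither $K_{j,\xi+\xi'}$ nor any of the players $L_{i,\xi_i}$, $R_{i,\xi'_i}$ with $i\in I_j$.
\end{itemize}

A set $A$ is in $\cA_2$ if:
\begin{itemize}
\item[(2a)] it contains neither $G_1$ nor $G_3$, and no $R$-player;
\item[(2b)] it contains at most one $L_{i,a}$ for each $i$, and at most one $T_{i,a,b}$ for each $(i,a)$;
\item[(2c)] there are no $j$, $\xi\in\Sigma^{I_j}$ and $b\in\{0,1\}^{I_j}$ such that $b$ violates $\varphi_j$ and $A$ contains $K_{j,\xi}$ together with all the players $T_{i,\xi_i,b_i}$, $i\in I_j$.
\end{itemize}

A set $A$ is in $\cA_3$ if:
\begin{itemize}
\item[(3a)] it contains neither $G_1$ nor $G_2$, no $L$-player and no $K$-player;
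\item[(3b)] it contains at most one $R_{i,a}$ for each $i$, and at most one $T_{i,a,b}$ for each $(i,a)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:structure}
The family $\cA(\Phi,\lambda)$ is a $Q_3$ adversary structure. For fixed $k$ and $\lambda$ it has $\Theta(n+m)$ players, and the sets outside it are recognized by a monotone formula of size $O(n+m)$.
\end{lemma}
\begin{proof}
Each condition in Definition~\ref{def:structure} is preserved when players are removed, so the family is an adversary structure. The number of players is $3+4n\lambda+\sum_j\lambda^{|I_j|}$. Each $\cA_t$ is defined by a conjunction of $O(n+m)$ conditions, each of which involves $O_{k,\lambda}(1)$ players. The failure of one such condition is a monotone function of constant size. So ``$A\notin\cA_t$'' has a monotone formula of size $O(n+m)$, and we take the AND of these three formulas.

Suppose that three sets in the structure cover all the players. A set that contains $G_t$ must lie in $\cA_t$, and it contains no other guard. So we can name the sets $A_1,A_2,A_3$, with $A_t\in\cA_t$.

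Fix $i\in[n]$. By (3a), every $L_{i,a}$ outside $A_1$ lies in $A_2$. By (2b) there is at most one such player, and by (1b) there is at least one. Call it $L_{i,u_i}$. In the same way, (2a), (3b) and (1b) show that exactly one player $R_{i,v_i}$ lies outside $A_1$. Put $x=u+v$. By this uniqueness, (1b) and (1c) imply that $A_1$ misses $T_{i,x_i,0}$ and $T_{i,x_i,1}$ for every $i$, and misses $K_{j,x|_{I_j}}$ for every $j$.

Each of $A_2$ and $A_3$ contains at most one of $T_{i,x_i,0}$ and $T_{i,x_i,1}$, and together they must contain both. So there is $z\in\{0,1\}^n$ with $T_{i,x_i,z_i}\in A_2$ for all $i$. Since $\Phi$ is unsatisfiable, $z$ violates some $\varphi_j$. The player $K_{j,x|_{I_j}}$ is not in $A_1$. It is not in $A_2$ by (2c), and it is not in $A_3$ by (3a). This is a contradiction.
\end{proof}

We can now turn a small strongly multiplicative scheme into a low-degree certificate.

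\begin{theorem}\label{thm:lift}
Let $\Phi$ be an unsatisfiable system on $n$ variables, let $0\le D<n$, and let $\lambda\ge6n/(D+1)$. If $\Phi$ has no certificate of degree $2D$ over $\F$, then every scheme over $\F$ that is strongly multiplicative for $\cA(\Phi,\lambda)$ has size at least $2^{D-1}$.
\end{theorem}
\begin{proof}
For $u,v\in\Sigma^n$ put $x=u+v$, and let $A_1(u,v)$ be the set of all players \emph{except}
\begin{equation}\label{eq:outside}
G_2,\ G_3;\qquad L_{i,u_i},\ R_{i,v_i},\ T_{i,x_i,0},\ T_{i,x_i,1}\quad(i\in[n]);\qquad K_{j,x|_{I_j}}\quad(j\in[m]).
\end{equation}
For $u,v\in\Sigma^n$ and $y\in Y$ let
\begin{align*}
A_2(u,y)&=\{G_2\}\cup\{L_{i,u_i}\}_{i}\cup\{T_{i,a,y_{i,a}}\}_{i,a}\cup\{K_{j,\xi}:(y_{i,\xi_i})_{i\in I_j}\text{ satisfies }\varphi_j\},\\
A_3(v,y)&=\{G_3\}\cup\{R_{i,v_i}\}_{i}\cup\{T_{i,a,1-y_{i,a}}\}_{i,a}.
\end{align*}
These sets lie in $\cA_1$, $\cA_2$ and $\cA_3$ respectively. To check (2c), note that $A_2(u,y)$ contains all the players $T_{i,\xi_i,b_i}$, $i\in I_j$, only when $b=(y_{i,\xi_i})_{i\in I_j}$. If this $b$ violates $\varphi_j$, then $K_{j,\xi}$ is not in the set.

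Suppose that $C$ is strongly multiplicative for $\cA(\Phi,\lambda)$ and has size $s<2^{D-1}$. For every $u$ and $y$, fix a locator $c^u(y)$ of $A_2(u,y)$. For every $v$ and $y$, fix a locator $d^v(y)$ of $A_3(v,y)$.

\begin{subclaim}\label{sub:good}
There are $u,v\in\Sigma^n$ such that the conclusion of Lemma~\ref{lem:main} holds at the pointer $x=u+v$ both for the map $c^u$ and for the map $d^v$.
\end{subclaim}
\begin{proof}
Choose $u$ and $v$ independently and uniformly. Conditioned on $u$, the map $c^u$ is fixed and $x$ is uniform. So the conclusion fails for $c^u$ with probability at most $s2^{-D}<1/2$. Conditioning on $v$ gives the same bound for $d^v$.
\end{proof}

Fix such $u$, $v$ and $x$, and let $\bar c,\bar d:\{0,1\}^n\to C$ be the two resulting maps. Write $K_j$ for $K_{j,x|_{I_j}}$.

\begin{subclaim}\label{sub:zeros}
Let $z\in\{0,1\}^n$ and $p\notin A_1(u,v)$. Then $\bar c(z)_p=0$ or $\bar d(z)_p=0$, unless $p=K_j$ for a constraint $\varphi_j$ that $z$ violates.
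\end{subclaim}
\begin{proof}
For every table $y$ with $y[x]=z$, the set $A_2(u,y)$ contains $G_2$, all the $L_{i,u_i}$, all the $T_{i,x_i,z_i}$, and every $K_j$ such that $z$ satisfies $\varphi_j$. By item~\ref{it:span} of Lemma~\ref{lem:main}, $\bar c(z)$ vanishes at these players. Likewise $\bar d(z)$ vanishes at $G_3$, at all the $R_{i,v_i}$, and at all the $T_{i,x_i,1-z_i}$. This accounts for every player in \eqref{eq:outside} other than the stated exceptions.
\end{proof}

Let $B_p$ be the bilinear forms that Definition~\ref{def:sm} provides for the set $A_1(u,v)$, and define
\[
h_j(z)=B_{K_j}\big(\bar c(z)_{K_j},\,\bar d(z)_{K_j}\big).
\]
Each $h_j$ has degree at most $2D$. By Subclaim~\ref{sub:zeros}, $h_j(z)=0$ whenever $z$ satisfies $\varphi_j$. By \eqref{eq:mult} and the same subclaim, for every $z$,
\[
1=\bar c(z)_0\,\bar d(z)_0=\sum_{p\notin A_1(u,v)}B_p\big(\bar c(z)_p,\bar d(z)_p\big)=\sum_{j=1}^mh_j(z).
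\]
So $h_1,\dots,h_m$ is a certificate of degree $2D$, contrary to our assumption.
\end{proof}

It remains to supply a system that is hard over every field. Tseitin's equations modulo a prime $q$ need linear degree in every characteristic other than $q$, as shown by Grigoriev \cite{Gri98} and by Buss, Grigoriev, Impagliazzo and Pitassi \cite{BGIP01}. We combine the cases $q=2$ and $q=3$ using one extra variable, and we include their argument in the form that we need. The only outside fact we use is the existence of expanders.

\begin{theorem}[\cite{LPS88}; see \cite{HLW06}]\label{thm:expander}
For infinitely many $m$ there is an explicit $14$-regular graph on $m$ vertices in which every set $S$ of at most $m/2$ vertices has at least $|S|$ edges leaving it.
\end{theorem}

Let $H$ be such a graph, with vertex set $[m]$ and with its edges oriented arbitrarily. The system $\Phi_H$ has a variable $z_*$, and two variables $z_{e,1},z_{e,2}$ for each edge $e$. Put $t_e=z_{e,1}+z_{e,2}\in\{0,1,2\}$. Let $b_1=1$, and $b_j=0$ for $j>1$. The constraint of vertex $j$ is
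\[
\varphi_j:\qquad\sum_{e\text{ leaving }j}t_e-\sum_{e\text{ entering }j}t_e\equiv b_j\pmod{2+z_*}.
\]
This system has $n=14m+1$ variables and width $29$. It is unsatisfiable, since adding all the constraints gives $0\equiv1$.

\begin{lemma}\label{lem:tseitin}
Over every field, $\Phi_H$ has no certificate of degree $d\le m/4-15$.
\end{lemma}
\begin{proof}
Suppose that $h_1,\dots,h_m$ is such a certificate over $\F$. Choose $q\in\{2,3\}$ different from the characteristic. After extending $\F$, we may assume that it contains a primitive $q$-th root of unity $\omega$.

Set $z_*=q-2$. For a vector $t$ with one entry $t_e\in\Z_q$ per edge, substitute $(z_{e,1},z_{e,2})=(0,0)$, $(1,0)$ or $(1,1)$ according as $t_e=0$, $1$ or $2$. This turns each $h_j$ into a function of $t$. The characters $\chi_a(t)=\omega^{\ip at}$ form a basis of the space of all functions of $t$. A monomial of degree at most $d$ depends on at most $d$ entries of $t$, so each $h_j$ is a linear combination of characters $\chi_a$ with $|\supp a|\le d$.

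For $\psi:[m]\to\Z_q$ and an edge $e$ from $j$ to $j'$, let $(\nabla\psi)_e=\psi(j)-\psi(j')$. If $\delta_j$ is the indicator of the vertex $j$, then $\varphi_j$ now reads $\ip{\nabla\delta_j}{t}=b_j$. Call $\psi$ \emph{small} if $|\supp\psi|\le m/4$. Every edge with exactly one endpoint in $\supp\psi$ lies in $\supp\nabla\psi$. By expansion, it follows that
\begin{equation}\label{eq:expand}
|\supp\psi|\le|\supp\nabla\psi|\qquad\text{for small }\psi .
\end{equation}
Two small functions with the same gradient are equal, because $H$ is connected and they have a common zero. We may therefore define a linear functional $\Lambda$ by
\[
\Lambda(\chi_a)=\begin{cases}\omega^{\ip\psi b}&\text{if }a=\nabla\psi\text{ for a small }\psi,\\0&\text{otherwise.}\end{cases}
\]
In particular $\Lambda(1)=1$.

Let $|\supp a|\le d$, let $r\in\Z_q$, and put $a'=a+r\nabla\delta_j$. Both $a$ and $a'$ have support of size at most $d+14\le m/4-1$. If one of them is the gradient of a small function, then by \eqref{eq:expand} that function has support of size at most $m/4-1$, and it stays small after a change at the vertex $j$. So either both are gradients of small functions, which then differ by $r\delta_j$, or neither is. In both cases,
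\begin{equation}\label{eq:shift}
\Lambda(\chi_a\,\chi_{r\nabla\delta_j})=\omega^{rb_j}\Lambda(\chi_a).
\end{equation}
The indicator function of $\varphi_j$ is $\theta_j=\frac1q\sum_{r\in\Z_q}\omega^{-rb_j}\chi_{r\nabla\delta_j}$. By \eqref{eq:shift} we get $\Lambda(h_j\theta_j)=\Lambda(h_j)$. But $h_j\theta_j=0$, so $\Lambda(h_j)=0$ for every $j$. This contradicts $\sum_jh_j=1$.
\end{proof}

Putting the pieces together gives Theorem~\ref{thm:main}, in the following explicit form.

\begin{corollary}\label{cor:main}
Let $H$ be a graph from Theorem~\ref{thm:expander} with $m\ge576$, let $\cA_H=\cA(\Phi_H,1000)$, and let $D=\lfloor m/8\rfloor-8$. Then $\cA_H$ is a $Q_3$ structure on $N=\Theta(m)$ players, and the sets outside it are recognized by a monotone formula of size $O(N)$. Over every field, every scheme that is strongly multiplicative for $\cA_H$ has size at least $2^{D-1}=2^{\Omega(N)}$.
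\end{corollary}
\begin{proof}
The first assertions are Lemma~\ref{lem:structure}. Since $2D\le m/4-16$, Lemma~\ref{lem:tseitin} shows that $\Phi_H$ has no certificate of degree $2D$. Since $D+1\ge m/8-8\ge m/9$ and $n\le15m$, we have $6n/(D+1)\le810<1000$. So Theorem~\ref{thm:lift} applies.
\end{proof}

\section{Abstractions and Generalizations}

\subsection{An abstract view of the lower bound}

The proof of Theorem~\ref{thm:lift} never used that the two locators come from the same code. In this section we state it for a pair of codes, and at the same time allow long secrets. An \emph{$\ell$-scheme} is a subspace of $\F^\ell\times\prod_p\F^{s_p}$, and its size is again $\sum_ps_p$.

\begin{definition}\label{def:pair}
Two $\ell$-schemes $E$ and $C$ form an \emph{error-locating pair} for $\cA$ if the following hold for every $A\in\cA$.
\begin{enumerate}
\item\label{it:private} For every $\tau\in\F^\ell$, each of $E$ and $C$ contains a word that has secret $\tau$ and vanishes on $A$.
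\item\label{it:erasure} There are bilinear maps $B_p$, for $p\notin A$, such that $\ip{a_0}{c_0}=\sum_{p\notin A}B_p(a_p,c_p)$ for all $a\in E$ and $c\in C$.
\end{enumerate}
\end{definition}

If a scheme allows the coordinatewise product of two secrets in $\F^\ell$ to be computed without $A$, then summing the coordinates gives item~\ref{it:erasure}. So the definition covers strongly multiplicative schemes with long secrets.

To explain the name, let us recall the decoder of \cite{CDG08,SSV17} in the case $\ell=1$. Write $a*c=(a_0c_0,(a_p\otimes c_p)_p)$, and let $E*C$ be the span of these words. Suppose we receive shares $w_p$ that agree with some $c\in C$ outside an unknown set $A\in\cA$. We solve the linear system
\[
a\in E,\qquad b\in E*C,\qquad a_0=1,\qquad a_p\otimes w_p=b_p\ \text{ for all }p .
\]
A locator $a$ of $A$, together with $b=a*c$, is a solution. For any solution, the word $b-a*c$ vanishes at all the players outside $A$, so its secret is zero by item~\ref{it:erasure}. Hence $b_0=c_0$, and the secret is recovered. Item~\ref{it:private} for $C$ plays no role in decoding; it says that $C$ is private.

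\begin{theorem}\label{thm:pairs}
Under the hypotheses of Theorem~\ref{thm:lift}, every error-locating pair $(E,C)$ of $\ell$-schemes over $\F$ for $\cA(\Phi,\lambda)$ satisfies $\size(E)+\size(C)\ge\ell\cdot2^D$.
\end{theorem}

With the parameters of Corollary~\ref{cor:main}, this is Theorem~\ref{thm:pairs-informal}. It also marks a limit of the decoder above. In the linear-size scheme for $\cA_H$, the $Q_3$ condition guarantees that the secret is determined after the shares of any set in $\cA_H$ are corrupted. Yet every code $E$ that completes this scheme to an error-locating pair has exponential size.

The proof needs a version of the main lemma in which a pointer is no longer good or bad, but admits a subspace of secrets.

\begin{lemma}\label{lem:vector}
Let $0\le D<n$ and $\lambda\ge6n/(D+1)$. Let $C$ be an $\ell$-scheme of size $s$. For each $y\in Y$, let $c(y):\F^\ell\to C$ be a linear map such that $c(y)\tau$ has secret $\tau$. Then there are subspaces $S_x\subseteq\F^\ell$, for $x\in\Sigma^n$, of average codimension at most $s2^{-D}$, with the following property. For every $x$ and every $\tau\in S_x$ there is a map $\bar c:\{0,1\}^n\to C$, with coordinates of degree at most $D$, such that for every $z$ the word $\bar c(z)$ has secret $\tau$ and lies in the sum of the images of the maps $c(y)$ with $y[x]=z$.
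\end{lemma}
\begin{proof}
We now work with functions from $Y$ to $\F^\ell$. Each share coordinate of $c(y)\tau$ has the form $\ip{f(y)}{\tau}$ for such a function $f$. Let $U$ be the span of these $s$ functions, and put
\[
W=V_{n-1}\otimes\F^\ell+V_{n-D-1}\cdot U,\qquad J_x=\{\eta\in\F^\ell:M_{x,[n]}\,\eta\in W\},\qquad S_x=J_x^\perp .
\]
The spaces $M_{x,[n]}\F^\ell$ are linearly independent modulo $V_{n-1}\otimes\F^\ell$. Hence, by \eqref{eq:dim},
\[
\sum_x\operatorname{codim}S_x=\sum_x\dim J_x\le s\cdot\dim V_{n-D-1}\le s\,\lambda^n2^{-D}.
\]

Let $\tau\in S_x$. Because $\tau$ is orthogonal to $J_x$, there is a linear functional that vanishes on $W$ and sends $M_{x,[n]}\eta$ to $\ip\tau\eta$ for every $\eta$. Write it as $f\mapsto\sum_y\ip{f(y)}{\beta(y)}$ with $\beta:Y\to\F^\ell$, and define
\[
\bar c(z)=(-1)^{n-|z|}\sum_{y:\,y[x]=z}c(y)\beta(y).
\]
Let $\bar f$ be the share coordinate of $\bar c$ that corresponds to $f$. Then $\mu_S(\bar f)=\sum_y\ip{M_{x,S}(y)f(y)}{\beta(y)}$, which is zero for $|S|<n-D$. Applying $\mu_S$ to each coordinate of the secret gives the vector $\sum_yM_{x,S}(y)\beta(y)$, which is $0$ for $|S|<n$ and $\tau$ for $S=[n]$. Observation~\ref{obs:dual} finishes the proof.
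\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Suppose that $\size(E)+\size(C)<\ell\,2^D$. We use the sets $A_1(u,v)$, $A_2(u,y)$ and $A_3(v,y)$ from the proof of Theorem~\ref{thm:lift}. Applying item~\ref{it:private} of Definition~\ref{def:pair} to a basis of $\F^\ell$ gives linear maps $c^u(y):\F^\ell\to E$ and $d^v(y):\F^\ell\to C$ that preserve the secret, and whose images vanish on $A_2(u,y)$ and $A_3(v,y)$ respectively.

Let $S^u_x$ and $\tilde S^v_x$ be the subspaces that Lemma~\ref{lem:vector} gives for $c^u$ and $d^v$. Choose $u$ and $v$ at random and put $x=u+v$. As in Subclaim~\ref{sub:good}, the expected sum of the two codimensions is at most $(\size(E)+\size(C))2^{-D}<\ell$. So for some $u$ and $v$ we have $\dim S^u_x+\dim\tilde S^v_x>\ell$. The two subspaces then cannot be orthogonal, and we may pick $\tau\in S^u_x$ and $\tau'\in\tilde S^v_x$ with $\ip\tau{\tau'}=1$.

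Let $\bar c$ and $\bar d$ be the maps that Lemma~\ref{lem:vector} gives for $\tau$ and $\tau'$. They satisfy Subclaim~\ref{sub:zeros}, with the same proof. Substituting them into item~\ref{it:erasure} for the set $A_1(u,v)$ gives
\[
1=\ip\tau{\tau'}=\sum_{j=1}^mB_{K_j}\big(\bar c(z)_{K_j},\bar d(z)_{K_j}\big)\qquad\text{for all }z .
\]
The $j$-th term has degree at most $2D$ and vanishes when $z$ satisfies $\varphi_j$. This is a certificate of degree $2D$, a contradiction.
\end{proof}

\subsection{Products of More Than Two Secrets}

A scheme $C$ is \emph{$d$-multiplicative} if there are $d$-linear forms $B_p$ such that
\begin{equation}\label{eq:dmult}
c^{(1)}_0\cdots c^{(d)}_0=\sum_{p}B_p\big(c^{(1)}_p,\dots,c^{(d)}_p\big)\qquad\text{for all }c^{(1)},\dots,c^{(d)}\in C .
\end{equation}
Fix $d\ge3$. Add new players $G_4,\dots,G_d$ to those of $\cA_H$, and let
\[
\cA_H^{(d)}=\cA_H\cup\{\{G_4\},\dots,\{G_d\}\}.
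\]
For $d=3$ nothing is added. The following is the formal version of Theorem~\ref{thm:d-informal}.

\begin{corollary}
The structure $\cA_H^{(d)}$ is $Q_d$, and over every field it is realized by a scheme of size $O_d(N)$. Every $d$-multiplicative scheme that realizes it has size at least $2^{D-1}=2^{\Omega(N)}$, where $D$ is as in Corollary~\ref{cor:main}.
\end{corollary}
\begin{proof}
A cover by $d$ sets must use the $d-3$ new singletons, and the other three sets cannot cover the original players. So the structure is $Q_d$.

A set lies outside $\cA_H^{(d)}$ exactly when two conditions hold. First, it contains a new player, or its original players form a set outside $\cA_H$. Second, for each $t\ge4$ it contains a player other than $G_t$. This is a monotone formula of size $O_d(N)$, which gives the scheme \cite{BL88}.

Now let $C$ be a $d$-multiplicative scheme that realizes $\cA_H^{(d)}$, and let $A\in\cA_H$. In \eqref{eq:dmult}, take $c^{(3)}$ to be a locator of $A$, and take $c^{(t)}$ to be a locator of $\{G_t\}$ for each $t\ge4$. What remains is a bilinear identity of the form \eqref{eq:mult} in $c^{(1)}$ and $c^{(2)}$, which involves only original players outside $A$. Hence deleting the shares of the new players leaves a scheme that is strongly multiplicative for $\cA_H$, and Corollary~\ref{cor:main} applies.
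\end{proof}

\end{document}
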